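\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Un}{\mathrm{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

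\begin{document}

\title[The Hodge conjecture for quaternionic abelian varieties]{The Hodge conjecture for two families of quaternionic abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weil classes are algebraic on every member of two complete families of abelian varieties with definite quaternionic multiplication: a ten-dimensional family of tenfolds with centre $\QQ$, and a six-dimensional family of twelvefolds with centre $\QQ(\sqrt5)$. The Hodge conjecture follows for all powers of their very general members, as does the generalized Hodge conjecture in the case of the tenfolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field and let $D = F \oplus Fi \oplus Fj \oplus Fk$ be Hamilton's quaternion algebra over $F$. We write $\tr = \mathrm{Tr}_{F/\QQ} \circ \mathrm{Re}\colon D \to \QQ$. A \emph{quaternionic abelian variety of rank $d$} is a complex abelian variety $A$, of dimension $2d[F:\QQ]$, on which $D$ acts up to isogeny, together with a polarization whose Rosati involution is the conjugation of $D$. Then $H_1(A;\QQ)$ is a $d$-dimensional right vector space over $D$, and the polarization equals $\tr T$ for a unique skew-Hermitian form $T$. We call $A$ \emph{standard} if the polarization can be chosen so that $T$ is isometric to
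\[
	T_d(x,y) = \bar x_1 i y_1 + \dotsb + \bar x_d i y_d.
\]
The quaternionic abelian varieties with a given form $T$ are parametrized, up to isogeny, by a Hermitian symmetric domain of dimension $[F:\QQ]\,d(d-1)/2$. We refer to this as a \emph{complete family}.

Every quadratic extension $K \subset D$ of $F$ is a CM field, and the subspace $\bigwedge_K^{2d} H^1(A;\QQ)$ of $H^{2d}(A;\QQ)$ consists of Hodge classes, called \emph{Weil classes} \cite{Weil}. For $d \geq 3$, the very general member of a complete family is simple of Albert type III, and its Weil classes are not polynomials in divisor classes \cite{Murty,Abd99}. Abdulali showed that they are the only obstacle to the Hodge conjecture for its powers \cite{Abd99}.

For an imaginary quadratic field $K$, the algebraicity of Weil classes has been established on the following families:
\begin{enumerate}[label=(\roman*)]
	\item fourfolds and split sixfolds of Weil type for $K = \QQ(\sqrt{-3})$ and $K=\QQ(\sqrt{-1})$, by Schoen \cite{Sch88,Sch98} and Koike \cite{Koike};
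	\item a complete family of quaternionic eightfolds, by van Geemen--Verra \cite{vGV};
	\item fourfolds and split sixfolds of Weil type for every $K$, by Markman \cite{Markman}; and
	\item split eightfolds of Weil type for every $K$, in a recent preprint of OpenAI \cite{OAI8}.
\end{enumerate}
In higher dimension there are results on proper subvarieties of the moduli spaces, such as the loci of Prym varieties of abelian covers \cite{Sch88,vGV,PZ} and the CM points \cite{OAICM}. To our knowledge, the problem has remained open for every complete family whose Weil classes have codimension at least five. The same is true in codimension at least three when $[K:\QQ] > 2$.

\smallbreak
We settle it for one family of each kind.

\begin{thm}\label{thm:main}
	Let $(F,d)$ be $(\QQ,5)$ or $(\QQ(\sqrt5),3)$, and let $A$ be a standard quaternionic abelian variety of rank $d$, so that $\dim A$ is $10$ or $12$, respectively.
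	\begin{enumerate}[label=\textup{(\alph*)}]
		\item The Weil classes of $A$ are algebraic, for every quadratic extension $K \subset D$ of $F$.
		\item If $A$ is very general, then the Hodge conjecture holds for all powers of $A$.
		\item If $A$ is very general and $F = \QQ$, then the generalized Hodge conjecture holds for all powers of $A$.
	\end{enumerate}
\end{thm}

The theorem concerns the form $T_d$ only. Other skew-Hermitian forms of the same rank, and higher ranks, are not treated here.

We uniformize the two families by Galois covers of the line with $13$ and $9$ branch points, whose groups are generated by quaternionic reflections. The model is the uniformization of principally polarized abelian sixfolds by $W(E_6)$-covers, due to Alexeev--Donagi--Farkas--Izadi--Ortega \cite{ADFIO}. As in their work, dominance is detected by letting branch points collide in pairs. In our case the monodromy of the degeneration accounts for all the moduli but four. The last four come from the quaternion cover of the torus studied by Herrlich--Schmith\"usen \cite{HS}, a curve which moves inside a fixed abelian surface. The algebraic cycles are ultimately those of Schoen, transported to non-abelian covers by Brauer induction.

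Section~\ref{sec:prelim} collects what we need on quaternionic abelian varieties and reduces (b) and (c) to (a). The covers are defined in Section~\ref{sec:construction}, where (a) is reduced to a statement about their periods. That statement is proved in Section~\ref{sec:computation}.

\section{Preliminaries}\label{sec:prelim}

Abelian varieties are considered up to isogeny. A complex cohomology class is \emph{algebraic} if it is a $\CC$-linear combination of cycle classes. A rational class with this property is a $\QQ$-linear combination of cycle classes.

\subsection{Oriented subspaces}

Let $A$ be an abelian variety. We say that a subspace $V \subset H^1(A;\CC)$ is \emph{oriented} if the line $\bigwedge^{\dim V} V \subset H^{\dim V}(A;\CC)$ consists of algebraic classes. A linear map $H^1(A';\CC) \to H^1(A;\CC)$ is \emph{geometric} if it is induced by an element of $\Hom(A,A') \otimes \CC$. The next lemma is standard. The cancellation in its second part was used by Schoen \cite{Sch98}.

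\begin{lem}\label{lem:formal}
	Let $V \subset H^1(A;\CC)$ and $V' \subset H^1(A';\CC)$.
	\begin{enumerate}[label=\textup{(\alph*)}]
		\item If $V'$ is oriented and a geometric map sends it isomorphically onto $V$, then $V$ is oriented.
		\item If two of $V$, $V'$ and $V \oplus V' \subset H^1(A \times A';\CC)$ are oriented, then so is the third.
		\item Let $f\colon \mathcal A \to S$ be a projective abelian scheme over a smooth connected variety, and let $\mathcal V \subset R^1f_*\CC$ be a local subsystem. If $\mathcal V_s$ is oriented for all $s$ in a non-empty Euclidean open set, then it is oriented for all $s \in S$.
	\end{enumerate}
\end{lem}

\begin{proof}
	Let $v$ and $v'$ span the top exterior powers of $V$ and $V'$.

	(a) The map $g \mapsto g^*v'$ is polynomial on $\Hom(A,A') \otimes \CC$. Its values on the Zariski-dense subset $\Hom(A,A')$ are algebraic, so all its values are.

	(b) A product of algebraic classes is algebraic. Conversely, assume that $v'$ and $v \otimes v'$ are algebraic. Homological and numerical equivalence agree on complex abelian varieties \cite{Lieberman}, so there is an algebraic class $c$ on $A'$ with $\int v' \cup c = 1$. The push-forward of $(v \otimes v') \cup (1 \otimes c)$ to $A$ is $v$.

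	(c) Let $Y$ be an irreducible component of a finite fibre product of relative Hilbert schemes of $\mathcal A/S$. The classes of the universal subschemes are flat over $Y$. Hence, if their span contains the top exterior power of $\mathcal V$ at one point of $Y$, it does so at every point. There are countably many such $Y$, all proper over $S$. The locus where $\mathcal V_s$ is oriented is therefore a countable union of closed subvarieties, and Baire's theorem applies.
\end{proof}

Our source of algebraic cycles is the following theorem of Schoen \cite{Sch88}; see also \cite[Theorem 1.2]{PZ}. It is obvious if the group is trivial or the quotient has genus at most one.

\begin{thm}\label{thm:schoen}
	Let a finite cyclic group act freely on a smooth connected projective curve $Z$, and let $\chi$ be a faithful character. Then the $\chi$-eigenspace of $H^1(Z;\CC) = H^1(\Jac Z;\CC)$ is oriented.
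\end{thm}

\subsection{Quaternionic abelian varieties}\label{sec:qav}

We refer to \cite{Shimura} and \cite[Chapter 9]{BL} for the following facts. Let $H$ be a right $D$-vector space of dimension $d$ with a non-degenerate skew-Hermitian form $T$. Let $\cD = \cD(H,T)$ be the set of complex structures on $H \otimes_\QQ \RR$ which commute with $D$ and are polarized by $\tr T$. The unitary group $U$ of $T$, viewed as an algebraic group over $\QQ$, satisfies
\[
	U(\RR) = \prod_{\sigma\colon F \to \RR} \SO^*(2d), \qquad \cD = \prod_{\sigma\colon F \to \RR} \SO^*(2d)/\Un(d).
\]
In particular, $\cD$ is a single point if $d = 1$. The group $U(\RR)$ is connected and, by real approximation, $U(\QQ)$ is dense in it. The quotient of $\cD$ by a sufficiently small congruence subgroup is a smooth quasi-projective variety carrying a projective abelian scheme.

Let $A$ correspond to a point of $\cD$. Since $D \otimes_\QQ \CC = \prod_\sigma M_2(\CC)$, we have
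\[
	H^1(A;\CC) = \bigoplus_\sigma V_\sigma \otimes \CC^2,
\]
where $D$ acts on the second factors. Each $V_\sigma$ has Hodge numbers $(d,d)$ and carries a non-degenerate symmetric form, and the identity component of $U_\CC$ is $\prod_\sigma \SO(V_\sigma)$. The subspaces $V_\sigma \otimes \ell$, for non-zero $\ell \in \CC^2$, are related by geometric maps. We say that $V_\sigma$ is oriented if one, and hence each, of them is.

The eigenspaces of a quadratic extension $K \subset D$ of $F$ have the form $V_\sigma \otimes \ell$, and their top exterior powers span the complexified space of Weil classes. Thus, \emph{the Weil classes are algebraic if and only if every $V_\sigma$ is oriented}. For $d=1$ this always holds, by the Lefschetz theorem on $(1,1)$-classes.

\begin{lem}\label{lem:dense}
	The set of points of $\cD$ at which every $V_\sigma$ is oriented is dense.
\end{lem}

\begin{proof}
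	An orthogonal basis of $H$ gives a point of $\cD$ at which $A$ is a product of quaternionic abelian varieties of rank one. The same holds along its $U(\QQ)$-orbit, which is dense. Now apply Lemma~\ref{lem:formal}(b).
\end{proof}

\subsection{Hodge classes on powers}

The following reduction is due to Abdulali \cite{Abd97,Abd99}. We include the argument in the form that we need.

\begin{prop}\label{prop:powers}
	Let $d \geq 3$, let $A$ correspond to a very general point of $\cD$, and assume that every $V_\sigma$ is oriented. Then the Hodge conjecture holds for all powers of $A$. If moreover $F = \QQ$ and $d$ is odd, then so does the generalized Hodge conjecture.
\end{prop}

\begin{proof}
	The Hodge group of $A$ is a connected subgroup of $U$. Since $A$ is very general, its Hodge tensors remain Hodge on all of $\cD$, so the real Lie algebra of the Hodge group contains every complex structure $J \in \cD$. These span an ideal of $\bigoplus_\sigma \mathfrak{so}^*(2d)$ which projects non-trivially to each simple factor. The complexified Hodge group is therefore $\prod_\sigma \SO(V_\sigma)$.

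	The cohomology of $A^m$ is the exterior algebra of $\bigoplus_\sigma V_\sigma \otimes \CC^{2m}$. By the first fundamental theorem for the special orthogonal group, its invariants are generated by those of degree two and by the subspaces $\bigwedge^{2d}V_\sigma \otimes \Sym^{2d}\CC^{2m}$. The former are combinations of divisor classes. The latter are spanned by the lines $\bigwedge^{2d}(V_\sigma \otimes \ell)$ with $\ell \in \CC^{2m}$, which are algebraic by Lemma~\ref{lem:formal}(a). This proves the first assertion.

	Assume now that $F = \QQ$ and that $d$ is odd, and write $V = V_\sigma$. Let $\Sigma \subset H^l(A^m;\QQ)$ be an irreducible sub-Hodge structure all of whose types $(p,q)$ satisfy $p,q \geq c$. We must show that $\Sigma$ is supported in codimension $c$. Choose a maximal torus of $\SO(V)$ whose standard characters are the weights of $V^{1,0}$. On a weight space, $p-q$ is then the sum of the coordinates of the weight. Let $\mu_1 \geq \dots \geq \mu_{d-1} \geq |\mu_d|$ be the highest weight of a constituent of $\Sigma_\CC$, and put $n = \mu_1 + \dots + \mu_{d-1} + |\mu_d|$. As $d-1$ is even, $(-\mu_1,\dots,-\mu_{d-1},\mu_d)$ is also a weight. One of these two weights has $|p-q| = n$, so $n \leq l - 2c$.

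	This constituent occurs in $V^{\otimes n}$, hence in $H^n(Y;\CC)$ for $Y = A^n$. By hard Lefschetz and semisimplicity, $\Sigma$ is the image of a map $H^{2\dim Y - n}(Y;\QQ) \to H^l(A^m;\QQ)$ commuting with the Hodge group. By the first assertion, this map is induced by a cycle of codimension $(l+n)/2$ on $Y \times A^m$. Its source is the Gysin image of the cohomology of a smooth $n$-dimensional linear section $Y' \subset Y$. Restricting the cycle to $Y' \times A^m$ and projecting to $A^m$, we see that $\Sigma$ is supported in codimension $(l-n)/2 \geq c$.
\end{proof}

\section{Construction of the families of covers}\label{sec:construction}

Let $M = D^r$, with scalars acting on the right and with the Hermitian form $\langle x,y\rangle = \sum_s \bar x_s y_s$. The \emph{reflection} with \emph{root} $v \neq 0$ is the involution
\[
	s_v(x) = x - 2v\,\frac{\langle v,x\rangle}{\langle v,v\rangle}.
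\]
It depends only on the line $vD$. Both of our families use the five roots
\[
	e_1 = (1,0), \quad e_2 = (1,1), \quad e_3 = (1,i), \quad e_4 = (1,j), \quad e_5 = (1,-k),
\]
completed by zeros to vectors of $D^r$. For $p,q$ in the quaternion group $Q = \{\pm1,\pm i,\pm j,\pm k\}$, we have
\[
	s_{(1,q)} = \begin{pmatrix} 0 & -\bar q \\ -q & 0\end{pmatrix}, \qquad s_{(1,p)}s_{(1,q)} = \diag(\bar pq, p\bar q).
\]
Hence $s_{e_1}\dotsb s_{e_5} = \diag(-1,1)\diag(i,-i)\diag(i,i) = 1$.

We add further roots $v_1,\dots,v_m$. Write $\zeta = (1+i+j+k)/2$, $\tau = (1+\sqrt5)/2$ and $\tau' = 1-\tau$.

\smallbreak\noindent
\emph{Case A:} $F = \QQ$, $r = 4$, $m = 4$ and
\[
	v_1 = (1,1,1,1), \quad v_2 = (1,i,j,k), \quad v_3 = (1,0,1,0), \quad v_4 = (0,0,1,k).
\]
\emph{Case B:} $F = \QQ(\sqrt5)$, $r = 3$, $m = 2$ and
\[
	v_1 = (\tau'\zeta,\, 1,\, \tau\bar\zeta), \quad v_2 = (1,0,1).
\]
In both cases the roots span $M$. Let $G$ be the group generated by the $5+m$ reflections. The roots are modelled on the quaternionic root systems of the Barnes--Wall and Leech lattices \cite{Cohen,CS}, but we need only the following fact.

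\begin{lem}
	The group $G$ is finite.
\end{lem}

\begin{proof}
	Rescale the roots to have $\langle v,v\rangle = 4$, by multiplying $e_1$ by $2$ and each root with exactly two non-zero entries by $1+i$ on the right. It suffices to find an order $\mathcal R \subset D$ such that all inner products of the rescaled roots lie in $2\mathcal R$. Indeed, their right $\mathcal R$-span is then a $G$-invariant lattice in $M$, and $G$ preserves the positive definite form $\tr\langle\cdot,\cdot\rangle$.

	Let $\cO = \ZZ[i,j,\zeta]$ be the Hurwitz order. The ideal $\mathfrak p = (1+i)\cO$ is two-sided and stable under conjugation, $\mathfrak p^2 = 2\cO$, and $q \equiv 1 \bmod \mathfrak p$ for all $q \in Q$. In Case A, every rescaled root has the form $(a+p_1,\dots,a+p_4)$ with $a \in \{0,1\}$, $p_s \in \mathfrak p$ and $\sum p_s \in 2\cO$. The inner product of two such vectors is
	\[
		4aa' + a\sum p_s' + a'\sum \bar p_s + \sum \bar p_s p_s' \in 2\cO.
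	\]

	In Case B we use the icosian order $\cI \supset \cO[\tau]$ \cite[Chapter 8, \S2]{CS}. Of its two Galois-conjugate versions, we take the one containing the quaternions whose coordinates are even permutations of $\frac12(\pm\tau,\pm1,\pm\tau',0)$. The inner products not involving $v_1$ lie in $2\cO$ as above. We have $\langle v_1,v_1\rangle = 4$ and $\langle 2e_1,v_1\rangle = 2\tau'\zeta$. The elements
	\[
		\alpha = (1-i)(\tau'\zeta - 1) = -\tau + i + \tau' j, \qquad \beta = (1-i)(\tau\bar\zeta - 1) = -1 + \tau' i - \tau j
	\]
	lie in $2\cI$. Hence so do the remaining inner products,
	\begin{align*}
		\langle (1,q,0)(1+i), v_1\rangle &= \alpha + (1-i)(1+\bar q), \\
		\langle v_2(1+i), v_1\rangle &= \alpha + \beta + 2(1-i). \qedhere
	\end{align*}
\end{proof}

Let $n = 5+2m$. We consider the connected $G$-covers $C \to \PP^1$ with $n$ branch points and monodromy
\[
	(s_{e_1},\dots,s_{e_5},\ s_{v_1},s_{v_1},\ \dots,\ s_{v_m},s_{v_m}).
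\]
To such a cover we attach the right $D$-vector space
\[
	H = (H_1(C;\QQ) \otimes_\QQ M)^G.
\]
It is the first homology of $\PP^1$ with local coefficients in $M$, where the coefficient space at a branch point with root $v$ is $M/vD$. The homology in degrees $0$ and $2$ vanishes because the roots span $M$. The Euler characteristic is $r(2-n) + n(r-1)$, so $d = \dim_D H = n-2r$.

The space $H$ inherits a Hodge structure from $C$. It is polarized by the form $\theta$ obtained by intersecting cycles and pairing their coefficients with $\tr\langle\cdot,\cdot\rangle$. Since $\theta(xa,y) = \theta(x,y\bar a)$ for $a \in D$, we can write $\theta = \tr T$. We get a quaternionic abelian variety $A(C)$, which is a factor of a power of $\Jac C$. Moving the branch points defines a holomorphic \emph{period map} from the universal cover of $\cM_{0,n}$ to $\cD(H,T)$. The dimensions are as follows:
\[
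	\begin{array}{|c|c|c|c|c|c|}
		\hline
		\text{Case} & n & d & \dim A(C) & \dim \cM_{0,n} & \dim \cD \\ \hline
		\text{A} & 13 & 5 & 10 & 10 & 10 \\ \hline
		\text{B} & 9 & 3 & 12 & 6 & 6 \\ \hline
	\end{array}
\]

We next compare the Weil classes of two members of the family. For any finite group $\Gamma$ acting on a curve $C$ and any complex representation $\rho$ of $\Gamma$, put
\[
	V(C,\rho) = (H^1(C;\CC) \otimes \rho)^\Gamma \subset H^1((\Jac C)^{\dim\rho};\CC).
\]
The inclusion depends on a basis of $\rho$, which is harmless by Lemma~\ref{lem:formal}(a). The use of Brauer induction to study the determinant of such a space is classical in the theory of $L$-functions \cite{Deligne}.

\begin{lem}\label{lem:compare}
	Let $\Gamma$ act faithfully on smooth connected projective curves $C$ and $C'$, and assume that there is an equivariant orientation-preserving diffeomorphism $C \to C'$. Then $V(C,\rho) \oplus V(C',\bar\rho)$ is oriented for every $\rho$.
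\end{lem}

\begin{proof}
	By Brauer's theorem, $\rho$ is an integer combination of representations $\Ind_{\Gamma'}^{\Gamma}\chi$ with $\dim\chi = 1$. By Lemma~\ref{lem:formal}(b), it suffices to treat these. Frobenius reciprocity identifies $V(C,\Ind_{\Gamma'}^{\Gamma}\chi)$ with $V(C/\ker\chi,\chi)$, and likewise for $C'$. These identifications and their inverses are geometric, being built from group elements, pull-backs and traces. We may therefore assume that $\Gamma$ is cyclic and that $\rho = \chi$ is a faithful character.

	Let $C''$ be the curve $C'$ with $g \in \Gamma$ acting as $g^{-1}$, so that $V(C',\bar\chi) = V(C'',\chi)$. If the action is free, we conclude by Theorem~\ref{thm:schoen}. If $C$ is rational, there is nothing to prove. Otherwise, glue every point of $C$ with non-trivial stabilizer to the corresponding point of $C''$. We get a connected nodal curve $Z_0$ on which $\Gamma$ acts freely away from the nodes, and the stabilizer of each node acts on its two branches by inverse characters. Thus $Z_0$ is an admissible $\Gamma$-cover of the stable curve $Z_0/\Gamma$, with no marked points. Such covers can be smoothed \cite{ACV}: there is a family $\mathcal Z \to S$ of nodal curves with $\Gamma$-action over a smooth connected pointed curve $(S,0)$, with fibre $Z_0$ at $0$, whose other fibres are smooth and have a free action.

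	Let $\epsilon \in \QQ[\Gamma]$ be the idempotent of the faithful characters. Every oriented edge of the dual graph of $Z_0$ is fixed by a non-trivial subgroup, so $\epsilon$ kills the homology of this graph. Hence the isogeny factor of the semi-abelian scheme $\Pic^0(\mathcal Z/S)$ cut out by $\epsilon$ has no toric part at $0$. It is an abelian scheme over $S$, whose fibre at $0$ is equivariantly isogenous to $\epsilon\Jac C \times \epsilon\Jac C''$. The $\bar\chi$-eigenspace of its first cohomology is oriented over $S \setminus \{0\}$ by Theorem~\ref{thm:schoen}. By Lemma~\ref{lem:formal}(c) it is oriented at $0$, where it equals $V(C,\chi) \oplus V(C'',\chi)$.
\end{proof}

\begin{prop}\label{prop:reduction}
	Assume that the image of the period map has non-empty interior. Then the Weil classes are algebraic at every point of $\cD(H,T)$.
\end{prop}

\begin{proof}
	Write $\Hom_\QQ(M,\CC) = \bigoplus_\sigma \rho_\sigma \otimes \CC^2$, with $G$ acting on the first factors and $D$ on the second. The character of $\rho_\sigma$ is half that of the real representation $M \otimes_{F,\sigma} \RR$, so $\bar\rho_\sigma \simeq \rho_\sigma$. The space $V_\sigma$ of $A(C)$ is identified with $V(C,\rho_\sigma)$ by geometric maps in both directions.

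	By Lemma~\ref{lem:dense}, the family contains a cover $C'$ for which every $V(C',\rho_\sigma)$ is oriented. By Lemmas~\ref{lem:compare} and~\ref{lem:formal}(b), the same is then true for every cover $C$ in the family. Thus every $V_\sigma$ is oriented on a non-empty open subset of $\cD$. We conclude by applying Lemma~\ref{lem:formal}(c) to an arithmetic quotient of $\cD$.
\end{proof}

It remains to verify the hypothesis of this proposition and to identify $T$.

\section{Computation of the period maps}\label{sec:computation}

\subsection{Five branch points}

We first study the covers with monodromy $(s_{e_1},\dots,s_{e_5})$ and branch points $a = (a_1,\dots,a_5)$. Here we work over $\QQ$: let $D_0$ be the algebra of rational quaternions and let $M_0 = D_0^2$, with standard basis $\eps_1,\eps_2$. Let $L$ be the first homology of $\PP^1$ with coefficients in $M_0$. It has dimension $5-4 = 1$ over $D_0$, so its Hodge structure is locally independent of $a$. Let $\ft$ be $L \otimes \RR$ with this complex structure. It is a two-dimensional complex vector space, dual to the corresponding space of holomorphic forms, and $D_0$ acts on it $\CC$-linearly on the right.

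Let $z$ be a further point of $\PP^1$, and identify the coefficient space at $z$ with $M_0$ by means of a path from the base point. Since the homology in degree zero vanishes, for each $u \in M_0$ there is a $1$-chain with boundary $z \otimes u$. Integration along it defines
\[
	\Psi(a,z;u) \in \ft.
\]
Locally, we choose the chains to be $D_0$-linear in $u$ and continuous in $(a,z)$. Then $\Psi$ is holomorphic in $(a,z)$. Another choice changes it by an element of $L$, that is, by a constant.

\begin{lem}\label{lem:core}
	\leavevmode
	\begin{enumerate}[label=\textup{(\alph*)}]
		\item The skew-Hermitian form of $L$ is isometric to $cT_1$ for some rational $c > 0$.
		\item Let $u_1,u_2$ be a $D_0$-basis of $M_0$, and let $w_1,w_2 \in \eps_1D_0$ be not both zero. Then every local branch of the map $\cM_{0,7} \to \ft^2$ given by
		\[
			(a,z_1,z_2) \longmapsto \bigl(\Psi(a,z_1;u_s) + \Psi(a,z_2;w_s)\bigr)_{s=1,2}
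		\]
		has rank four at a general point.
	\end{enumerate}
\end{lem}

\begin{proof}
	The five reflections permute the sixteen vectors $\eps_sq$, with $s \in \{1,2\}$ and $q \in Q$. Let $X \to \PP^1$ be the corresponding cover of degree $16$. The group $Q$ acts on $X$ by right multiplication, and $E = X/Q$ is the double cover of $\PP^1$ branched at $a_2,\dots,a_5$. The cover $X \to E$ is branched at a single point $o$, which lies over $a_1$, and its local monodromy is $-1$. A loop around $o$ is a commutator, so the monodromy group is non-abelian and equals $Q$. Thus $X$ is the quaternion cover of the elliptic curve $(E,o)$. By \cite{HS}, it is the genus-three curve
	\[
		X_\lambda\colon\quad y^4 = x(x-1)(x-\lambda),
	\]
	where $\lambda$ is a Legendre parameter of $E$, and $-1 \in Q$ acts by $\iota(x,y) = (x,-y)$.

	The representation $M_0$ is the $\iota$-anti-invariant part of the permutation representation on the sixteen vectors. Hence $L$ is the anti-invariant part of $H_1(X;\QQ)$, and $\ft$ is dual to the span of $dx/y^3$ and $x\,dx/y^3$.

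	\smallbreak
	(a) Identify $L$ with $D_0$, so that its form is $(b,b') \mapsto \bar bqb'$ for a pure quaternion $q$. The complex structure commutes with right multiplication and preserves the form, so it is left multiplication by $\pm q/|q|$. On the other hand, the automorphism $y \mapsto \sqrt{-1}\,y$ multiplies both differentials above by $\sqrt{-1}$, so the complex structure preserves $L$. Therefore $|q| \in \QQ$. By the Skolem--Noether theorem, $q = |q|\,bib^{-1}$ for some $b \in D_0^\times$, and then $\bar bqb = |q|\,|b|^2\,i$.

	\smallbreak
	(b) For $p \in X_\lambda$, let $\Phi(\lambda,p) = \frac12\int_{\iota p}^{p}$. As $\lambda$ ranges over a small disc, this gives a holomorphic family of maps from $X_\lambda$ to a fixed torus $\ft/\Lambda$. They are immersions, because $dx/y^3$ vanishes only at infinity and $x\,dx/y^3$ only at $x = 0$. Let $N$ be the normal line bundle:
	\[
		0 \to T_{X_\lambda} \to \cO_{X_\lambda} \otimes \ft \to N \to 0.
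	\]
	Since $H^0(T_{X_\lambda}) = 0$, we can regard $\ft$ as a subspace of $H^0(N)$. The derivative $\partial_\lambda\Phi$ defines a section $\nu \in H^0(N)$, whose image in $H^1(T_{X_\lambda})$ is, up to sign, the Kodaira--Spencer class. The family $X_\lambda$ is not isotrivial, so
	\begin{equation}\label{eq:KS}
		\nu \notin \ft \quad\text{for general } \lambda.
	\end{equation}

	After applying an element of $\mathrm{GL}_2(D_0)$ to $\ft^2$, we may assume that $u_s = \eps_s$ and $w_s = \eps_1b_s$, with $(b_1,b_2) \neq (0,0)$. The pairs $(z_1,\eps_1)$, $(z_1,\eps_2)$ and $(z_2,\eps_1)$ are points $p_1$, $p_2$ and $p_3$ of $X$. Let $P_1,P_2,P_3$ be their images in $E$. The double cover $E \to \PP^1$ is given by the pencil $|P_1+P_2|$, and $a_1,z_1,z_2$ are the images of $o,P_1,P_3$. Hence $(a,z_1,z_2)$ can be recovered locally from $(\lambda,p_1,p_2,p_3)$, and these are local coordinates on the four-dimensional space $\cM_{0,7}$. Up to a constant, our map is
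	\[
		\bigl(\Phi(\lambda,p_1) + \Phi(\lambda,p_3)b_1,\ \ \Phi(\lambda,p_2) + \Phi(\lambda,p_3)b_2\bigr).
	\]

	Fix a general $\lambda$ and a point $p_3$. Let $\xi,\eta \in \ft$ be the derivatives of $\Phi(\lambda,p_3)$ with respect to $p_3$ and $\lambda$. Note that $\xi \neq 0$. The derivatives of our map with respect to $p_1$ and $p_2$ are independent, and the quotient of $\ft^2$ by their span is $N_{p_1} \oplus N_{p_2}$. The determinant of the other two derivatives in this quotient is the value at $(p_1,p_2)$ of
	\[
		\xi b_1 \otimes (\nu + \eta b_2) - (\nu + \eta b_1) \otimes \xi b_2 \ \in\ H^0(N) \otimes H^0(N).
	\]
	Reducing the second factor modulo $\ft$ gives $\xi b_1 \otimes \nu$, and reducing the first gives $-\nu \otimes \xi b_2$. By \eqref{eq:KS}, at least one of these is non-zero. The determinant is therefore a non-zero section of $N \boxtimes N$ on $X_\lambda \times X_\lambda$, and it does not vanish at a general $(p_1,p_2)$.
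\end{proof}

\subsection{Colliding branch points}

We return to Cases A and B, and degenerate the marked line to the following stable curve. Its \emph{main component} carries $a_1,\dots,a_5$ and two nodes $z_1,z_2$. For each $1 \leq h \leq m$, there is a \emph{tail} carrying the two branch points with root $v_h$.
\begin{itemize}
	\item In Case A, tails $1$ and $2$ are attached to an unmarked component, which is attached at $z_1$. Tails $3$ and $4$ are joined to $z_2$ in the same way. There are $\kappa = 6$ nodes.
	\item In Case B, tails $1$ and $2$ are attached at $z_1$ and $z_2$, respectively. There are $\kappa = 2$ nodes.
\end{itemize}
Every component other than the main one has three special points, so these curves form a stratum of $\overline{\cM}_{0,n}$ isomorphic to $\cM_{0,7}$. We choose the generating loops of the fundamental group to reach the tails along paths that follow this tree. These paths identify the coefficient space at each node with $M$. The monodromy around each node is trivial.

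Identify $M_0 \otimes_\QQ F$ with the span of $e_1,\dots,e_5$ in $M$, and let
\[
	R = \Bigl\{ x \in D^m \ \Big|\ \sum_h v_hx_h \in M_0 \otimes F \Bigr\}.
\]
It has dimension $m-r+2$ over $D$, so $d = 2\dim_D R + 1$. For a node $e$ and $x \in R$, put
\[
	\varphi_e(x) = \sum_h v_hx_h, \qquad q_e(x) = \tr\langle\varphi_e(x),\varphi_e(x)\rangle,
\]
where the sum runs over the tails which $e$ separates from the main component. Let $u(x)$ and $w(x)$ be the orthogonal projections of $\varphi_{z_1}(x)$ and $\varphi_{z_2}(x)$ to $M_0 \otimes F$. We extend $\QQ$-linear maps $F \to \QQ$ to maps $M_0 \otimes F \to M_0$. Consider the following conditions:
\begin{enumerate}
	\item \label{cond1} the $\kappa$ rational quadratic forms $q_e$ on $R$ are linearly independent; and
	\item \label{cond2} there are $x^{(1)},x^{(2)} \in R$ and $\QQ$-linear maps $l_1,l_2\colon F \to \QQ$ such that the vectors $u_s = l_s(u(x^{(s)}))$ form a $D_0$-basis of $M_0$, while the vectors $w_s = l_s(w(x^{(s)}))$ lie in $\eps_1D_0$ and are not both zero.
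\end{enumerate}

\begin{prop}\label{prop:degeneration}
	The form $T$ is isometric to $cT_d$ for some rational $c > 0$. If \eqref{cond1} and \eqref{cond2} hold, then the period map is a local isomorphism at some point.
\end{prop}

\begin{proof}
	Take a polydisc $\Delta$ around a point of the stratum, with coordinates $y \in \CC^4$ along the stratum and plumbing parameters $t = (t_e)$ for the nodes. As the monodromy around the nodes is trivial, the $G$-covers extend to a family of nodal curves $C_{y,t}$ over $\Delta$. Each node over $e$ has local equation $\alpha\beta = t_e$.

	\smallbreak
	\emph{Homology.} Suppose that all $t_e \neq 0$, and let $\gamma_e$ be the loop around the neck $e$ of the base. The classes $\gamma_e \otimes b$, with $b \in M$, span an isotropic subspace $W \subset H$. The \emph{flux} of a cycle through $\gamma_e$ is the sum of the coefficients with which it crosses $\gamma_e$ towards the main component. Cut the sphere along all the $\gamma_e$. The homology in degree zero of each piece is the quotient of $M$ by the span of the roots of its branch points. A collection of vectors is the collection of fluxes of a cycle exactly when, for each piece, their signed sum over its boundary vanishes in this quotient. These are precisely the collections $(\varphi_e(x))_e$ with $x \in R$.

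	We obtain a surjection $H \to R$, through which we view $\varphi_e$, $q_e$, $u$ and $w$ as functions on $H$. For a suitable orientation of $\gamma_e$,
	\begin{equation}\label{eq:flux}
		\theta(\gamma_e \otimes b, x) = \tr\langle b,\varphi_e(x)\rangle.
	\end{equation}
	The kernel of $H \to R$ is therefore $W^\perp$, and $\dim_D W = \dim_D R$.

	Represent a generator of $L$ by a cycle on the main component which avoids the necks. This embeds $L \otimes F$ isometrically in $W^\perp$. Its orthogonal complement in $H$ has dimension $d-1 = 2\dim_D W$ and contains $W$, so it is a sum of hyperbolic planes. Let $c$ be as in Lemma~\ref{lem:core}(a). A hyperbolic plane is isometric to $\diag(ci,-ci)$, and hence to $cT_2$, since $\bar\jmath\, ij = -i$. Thus $T \simeq cT_d$.

	\smallbreak
	\emph{Normalized differentials.} The spaces
	\[
		\Omega_{y,t} = \bigl(H^0(C_{y,t},\omega_{C_{y,t}}) \otimes \Hom_\QQ(M,\CC)\bigr)^G
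	\]
	form a holomorphic vector bundle $\Omega$ on $\Delta$. Let $\Omega_0 = (\ft \otimes_\QQ F)^*$ be the $(1,0)$-part of $\Hom_\QQ(L \otimes F,\CC)$, which does not depend on $y$. Taking the periods over $W$, and the $(1,0)$-part of the periods over $L \otimes F$, defines a holomorphic bundle map
	\begin{equation}\label{eq:frame}
		\Omega \longrightarrow \Hom_\QQ(W,\CC) \oplus \Omega_0
	\end{equation}
	between bundles of the same rank. It is injective at $t = 0$. Indeed, a form in its kernel has no residues, so it is holomorphic on each component. The components which do not lie over the main one are rational, and the monodromy of the main component is trivial on the orthogonal complement of $M_0 \otimes F$. The form thus belongs to $\Omega_0$, and so it vanishes.

	After shrinking $\Delta$, the map \eqref{eq:frame} is an isomorphism. For $\eta \in \Omega_0$ and $x \in H$, let $\omega_\eta$ and $\omega^x$ be the sections of $\Omega$ with images $(0,\eta)$ and $(\theta(\cdot,x)|_W,0)$. On a smooth fibre, these normalizations involve only the subspace $\Omega_{y,t} \subset \Hom_\QQ(H,\CC)$. The multivalued functions
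	\[
		f_{x,\eta} = \int_x\omega_\eta, \qquad g_x = \int_x\omega^x
	\]
	are therefore, locally, pull-backs of holomorphic functions under the period map. Since $\dim\cD = \kappa+4$, it suffices to find $\kappa+4$ of them with independent differentials.

	\smallbreak
	\emph{Asymptotics.} For every holomorphic section $\omega$ of $\Omega$ and every $x \in H$,
	\begin{equation}\label{eq:asymptotics}
		\int_x\omega = \pm\sum_e \frac{\log t_e}{2\pi\sqrt{-1}}\int_{\gamma_e \otimes \varphi_e(x)}\omega \ +\ (\text{a holomorphic function on } \Delta).
	\end{equation}
	To see this, expand $\omega$ on a neck in the forms $\alpha^\mu\beta^{\mu'}d\alpha/\alpha$ with $\mu,\mu' \geq 0$, and integrate from $\beta = 1$ to $\alpha = 1$. A term with $\mu \neq \mu'$ gives $(t_e^{\mu'} - t_e^{\mu})/(\mu-\mu')$. A term with $\mu = \mu'$ gives $-t_e^\mu\log t_e$, and these are the terms which make up the period around the neck. The same computation shows that, if all periods of $\omega$ over $W$ vanish, then the value of \eqref{eq:asymptotics} at $t = 0$ is the integral along the limiting chain.

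	By \eqref{eq:flux} and \eqref{eq:asymptotics},
	\[
		g_x = \pm\sum_e \frac{\log t_e}{2\pi\sqrt{-1}}\,q_e(x) + (\text{a holomorphic function on } \Delta),
	\]
	while $f_{x,\eta}$ is holomorphic on $\Delta$. At $t = 0$, only the part of $x$ on the main component, with its coefficients projected to $M_0 \otimes F$, contributes to $f_{x,\eta}$. This chain has boundary $-z_1 \otimes u(x) - z_2 \otimes w(x)$. Extending $\Psi$ by $F$-linearity, we get
	\[
		f_{x,\eta}|_{t=0} = -\eta\bigl(\Psi(a,z_1;u(x)) + \Psi(a,z_2;w(x))\bigr) + \text{constant}.
	\]

	By \eqref{cond1}, there are $\kappa$ classes $x$ for which the square matrix $(q_e(x))$ is invertible. We take the corresponding functions $g_x$. We also take the four functions $f_{x,\eta}$ in which $x$ lifts $x^{(s)}$ and $\eta = \eta' \otimes l_s$, where $s \in \{1,2\}$ and $\eta'$ runs through a basis of $\ft^*$. By \eqref{cond2} and Lemma~\ref{lem:core}(b), their restrictions to $t = 0$ have independent differentials at a general $y$.

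	Differentiate these $\kappa+4$ functions along the vector fields $t_e\,\partial/\partial t_e$ and $\partial/\partial y$. The resulting matrix is holomorphic on $\Delta$, and at $t = 0$ it equals
	\[
		\begin{pmatrix}
			\pm(2\pi\sqrt{-1})^{-1}(q_e(x)) & * \\
			0 & \partial f/\partial y
		\end{pmatrix}.
	\]
	It is invertible for general $y$, and hence at nearby points with all $t_e \neq 0$.
\end{proof}

\subsection{The two sets of roots}

We now check \eqref{cond1} and \eqref{cond2}.

\smallbreak
\emph{Case A.} The space $R$ is defined by the vanishing of the last two coordinates of $\sum v_hx_h$:
\[
	x_1 + jx_2 + x_3 + x_4 = 0, \qquad x_1 + kx_2 + kx_4 = 0.
\]
Thus $x_1,x_2$ are coordinates on $R$, and
\[
	x_3 = -(1+k)x_1 + (1-j)x_2, \qquad x_4 = kx_1 - x_2.
\]
Each $q_e$ can be written uniquely as $c_1|x_1|^2 + c_2|x_2|^2 + 2\,\mathrm{Re}(\bar x_1 b\, x_2)$ with $c_1,c_2 \in \QQ$ and $b \in D$. The nodes of tails $1$ and $2$ give $4|x_1|^2$ and $4|x_2|^2$. The other four forms are, up to positive scalars:
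\[
	\begin{array}{|c|c|c|}
		\hline
		\text{Node} & \text{Form} & b \\ \hline
		\text{tail } 3 & |x_3|^2 & -1+i+j+k \\ \hline
		\text{tail } 4 & |x_4|^2 & k \\ \hline
		z_1 & |v_1x_1 + v_2x_2|^2 & 1+i+j+k \\ \hline
		z_2 & |x_3|^2 + |x_1+jx_2|^2 + |x_1+kx_2|^2 & -1+i+2j+2k \\ \hline
	\end{array}
\]
The rational span of the last column contains $k$, $1$ and $j+k$, hence also $j$ and $i$. This proves \eqref{cond1}. Furthermore,
\[
	u(x) = (1,1)x_1 + (1,i)x_2, \qquad w(x) = \eps_1x_3.
\]
Let $x^{(1)}$ and $x^{(2)}$ have coordinates $(x_1,x_2) = (1,0)$ and $(0,1)$, and let $l_1 = l_2$ be the identity. Then $u_1 = (1,1)$ and $u_2 = (1,i)$ form a basis of $M_0$, while $w_1 = -\eps_1(1+k)$ and $w_2 = \eps_1(1-j)$. This proves \eqref{cond2}.

\smallbreak
\emph{Case B.} The space $R$ is defined by $x_2 = -\tau\bar\zeta x_1$. The two forms are $\mathrm{Tr}_{F/\QQ}(4\bar x_1x_1)$ and $\mathrm{Tr}_{F/\QQ}(2\tau^2\bar x_1x_1)$. They take the values $(8,6)$ at $x_1 = 1$ and $(12,4)$ at $x_1 = \tau'$, which proves \eqref{cond1}. For the element $x$ with $x_1 = 1$, we have
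\[
	u(x) = (\tau'\zeta,1) = (\zeta,1) + \tau(-\zeta,0), \qquad w(x) = -\tau\,\eps_1\bar\zeta.
\]
Take $x^{(1)} = x^{(2)} = x$, and let $l_1,l_2$ be the basis dual to $1,\tau$. Then $u_1 = (\zeta,1)$ and $u_2 = (-\zeta,0)$ form a basis of $M_0$, while $w_1 = 0$ and $w_2 = -\eps_1\bar\zeta$. This proves \eqref{cond2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	By Proposition~\ref{prop:degeneration}, $T \simeq cT_d$ with $c > 0$ rational. Every standard quaternionic abelian variety of rank $d$ therefore corresponds to a point of $\cD(H,T)$. By the same proposition and the verifications above, the image of the period map has non-empty interior. Proposition~\ref{prop:reduction} gives (a), and Proposition~\ref{prop:powers} then gives (b) and (c).
\end{proof}

\end{document}
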